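\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\BPL}{B\widetilde{SPL}}
\newcommand{\dev}{\operatorname{dev}}

\begin{document}

\title{Homeomorphic hyperbolic manifolds that are not diffeomorphic}
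\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $n\geq 15$, we produce arbitrarily many complete hyperbolic $n$-manifolds that are homeomorphic to one another but pairwise non-diffeomorphic. The examples are convex cocompact and their groups are quasiconformally conjugate. Thus smooth rigidity, which holds for hyperbolic manifolds of finite volume, fails in infinite volume.
\end{abstract}

\section{Introduction.}

This paper concerns the question of whether the topology of a hyperbolic manifold determines its smooth structure. Hyperbolic manifolds will be connected, complete and of constant curvature $-1$. We call $N=\Hy^n/\Gamma$ \emph{convex cocompact} if $\ol N=(\Hy^n\cup\Omega)/\Gamma$ is compact, where $\Omega\subset\mathbb S^{n-1}$ is the domain of discontinuity of $\Gamma$. Smooth manifolds carry the PL structures given by their smooth triangulations, and cohomology has integer coefficients unless others are shown.

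Homeomorphic hyperbolic $n$-manifolds are diffeomorphic if $n\leq3$. The same holds in every dimension if both have finite volume, by the theorems of Mostow~\cite{mostow} and Prasad~\cite{prasad}. The exotic smoothings found by Farrell and Jones~\cite{fj1,fj2} carry metrics whose curvature is close to $-1$ but not constant. We show that in infinite volume the curvature can be exactly $-1$ on both manifolds. We know of no earlier example of this kind.

\begin{theorem}\label{main}
For every $n\geq15$, there are orientable, convex cocompact hyperbolic $n$-manifolds $N_0$ and $N_1$ such that:
\begin{enumerate}
\item\label{itpl} There is a PL homeomorphism $\ol N_0\to\ol N_1$. It restricts to a bi-Lipschitz homeomorphism $N_0\to N_1$.
\item\label{itpont} The Pontryagin class $p_2(N_0)$ is zero, while $p_2(N_1)$ has order $7$. In particular, $N_0$ and $N_1$ are not diffeomorphic.
\item\label{itbdry} The closed, conformally flat manifolds $\partial\ol N_0$ and $\partial\ol N_1$ are PL homeomorphic but not diffeomorphic.
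\item\label{itcover} $N_0$ and $N_1$ have isometric $7$-sheeted covers.
\end{enumerate}
Moreover, for every $r$, there are $r$ convex cocompact hyperbolic $n$-manifolds that are pairwise bi-Lipschitz homeomorphic and pairwise non-diffeomorphic.
\end{theorem}

Douady and Earle~\cite{de} extended each quasisymmetric homeomorphism of the circle to a diffeomorphism of $\Hy^2$, in a way that commutes with M\"obius transformations. By Theorem~\ref{main}, no such extension exists in high dimensions. See~\cite{kap} for a survey of the notions of equivalence between higher-dimensional Kleinian groups.

\begin{corollary}\label{corext}
For every $n\geq15$, there are two torsion-free, convex cocompact groups of isometries of $\Hy^n$ that are conjugate by a quasiconformal homeomorphism of $\mathbb S^{n-1}$, but by no diffeomorphism of $\Hy^n$. Hence one cannot assign to each quasiconformal homeomorphism $f$ of $\mathbb S^{n-1}$ a diffeomorphism $E(f)$ of $\Hy^n$ so that $E(gfh)=gE(f)h$ for all M\"obius transformations $g,h$.
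\end{corollary}

The manifolds $N_0$ and $N_1$ are total spaces of flat vector bundles over one hyperbolic $9$-manifold. In Section~\ref{secbundles} we choose these bundles, using Milnor's discovery~\cite{milnor} that $7$-torsion in $p_2$ is not a PL invariant. The main work is to find a hyperbolic base on which the relevant torsion class survives. This is done by the Realization Theorem (Theorem~\ref{realize}), which transfers group cohomology classes from open parallelizable manifolds to convex cocompact hyperbolic manifolds of the same dimension. Its proof uses closed manifolds containing totally geodesic hypersurfaces with very wide collars, which are described in Section~\ref{secarith}. Our method leaves the dimensions $4\leq n\leq14$ open.

\section{Two flat bundles with PL homeomorphic disk bundles.}\label{secbundles}

Let $\chi\colon\Z/7\to U(1)$ be the character with $\chi(1)=e^{2\pi i/7}$. Its first Chern class $x$ generates $H^2(\Z/7)$, and $x^k$ generates $H^{2k}(\Z/7)\cong\Z/7$ for every $k\geq1$. Consider the representations
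\[
\sigma_0=\chi^3\oplus1\oplus1,\qquad \sigma_1=\chi\oplus\chi\oplus1
\]
of $\Z/7$ in $U(3)\subset SO(6)$. Let $\xi_0,\xi_1$ be the associated oriented real bundles of rank $6$ over $B\Z/7$. Both have zero Euler class, and their total Pontryagin classes are
\begin{equation}\label{eqpont}
p(\xi_0)=1+9x^2=1+2x^2,\qquad p(\xi_1)=(1+x^2)^2=1+2x^2+x^4.
\end{equation}

\begin{theorem}\label{thmbundles}
Let $W$ be a compact smooth manifold of dimension at most $10$, possibly with boundary, and let $\psi\colon W\to B\Z/7$ be a map. Then the total spaces of the disk bundles of $\psi^*\xi_0$ and $\psi^*\xi_1$ are PL homeomorphic.
\end{theorem}

We will use the following classical facts. Here $SG_k$ is the monoid of degree-one self-maps of $\mathbb S^{k-1}$.
\begin{enumerate}
\item[(a)] Oriented PL block bundles of rank $k$ over finite polyhedra are classified by a simply connected space $\BPL_k$. There is a map $BSO_k\to\BPL_k$, compatible with stabilization, that takes a vector bundle over a compact smooth manifold to a block bundle whose total space triangulates the disk bundle~\cite{rs}.
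\item[(b)] For $k\geq3$, there is a fibration $G/PL\to\BPL_k\to BSG_k$. Stabilization maps it to the fibration $G/PL\to BSPL\to BSG$ by an equivalence on fibers~\cite[Part~III]{rs}.
\item[(c)] For $i\geq1$, the group $\pi_i(G/PL)$ is $0,\ \Z/2,\ 0,\ \Z$ when $i\equiv1,2,3,0 \pmod 4$, respectively~\cite{mm}.
\item[(d)] The cokernel of $\pi_8(BSO)\to\pi_8(BSPL)$ is the group $\Z/28$ of homotopy $7$-spheres~\cite{hm,km}.
\item[(e)] For $1\leq j\leq10$, the group $\pi_{5+j}(\mathbb S^5)$ and the stable stem $\pi_j^s$ are finite, of order prime to $7$~\cite{serre}.
\end{enumerate}

\begin{lemma}\label{lemhomotopy}
Let $T=\BPL_6$. Then:
\begin{enumerate}
\item $\pi_9(T)$ and $\pi_{10}(T)$ are finite, of order prime to $7$.
\item The image of $\pi_8(BSO_6)\to\pi_8(T)$ is contained in $7\,\pi_8(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
All groups involved are finitely generated, and we localize them at $7$. Evaluation at a point gives a fibration $SG_6\to\mathbb S^5$ whose fiber is a component of $\Omega^5\mathbb S^5$. By (e), the localized groups $\pi_i(BSG_6)$ and $\pi_i(BSG)$ vanish for $7\leq i\leq11$. Hence (b) gives isomorphisms
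\[
\pi_i(G/PL)_{(7)}\cong\pi_i(T)_{(7)}\cong\pi_i(BSPL)_{(7)},\qquad i=8,9,10,
\]
the second of which is induced by stabilization. Item 1 now follows from (c). For $i=8$ these groups are $\Z_{(7)}$, and (d) shows that the image of $\pi_8(BSO)$ lies in $7\Z_{(7)}$. Therefore $\pi_8(BSO_6)$ has zero image in $\pi_8(T)\otimes\Z/7$, which is item 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmbundles}]
Give $B\Z/7$ the usual cell structure of the infinite lens space, and let $X$ be its $10$-skeleton. Since $\psi$ can be homotoped into $X$, fact (a) reduces us to showing that the two maps $X\to BSO_6\to T$ defined by $\xi_0$ and $\xi_1$ are homotopic.

Suppose that two maps from $X$ to a simply connected space $Q$ are homotopic on the $(i-1)$-skeleton. A choice of homotopy gives an obstruction class $d_i\in H^i(X;\pi_i(Q))$, which is natural in $Q$. If $d_i=0$, the maps are homotopic on the $i$-skeleton. For an abelian group $A$ and $1\leq i\leq10$, the group $H^i(X;A)$ is $A/7A$ if $i$ is even, and is $\{a\in A\mid 7a=0\}$ if $i$ is odd.

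First take $Q=BSO_6$. Its homotopy groups in degrees $2,\ldots,7$ are $\Z/2,\,0,\,\Z,\,0,\,\Z,\,0$. In this range, only $d_4$ and $d_6$ can be nonzero, and each lies in a group of order $7$. The class $p_1$ takes the value $\pm2$ on a generator of $\pi_4(BSO_6)$, and the Euler class $e$ takes the value $\pm2$ on a generator of $\pi_6(BSO_6)$. Thus, by~\eqref{eqpont}, we obtain successively
\[
\pm2d_4=p_1(\xi_1)-p_1(\xi_0)=0,\qquad \pm2d_6=e(\xi_1)-e(\xi_0)=0.
\]
So the two maps to $BSO_6$ are homotopic on the $7$-skeleton.

Now compose this homotopy with the map $BSO_6\to T$. The resulting obstruction in $H^8(X;\pi_8(T))=\pi_8(T)/7\pi_8(T)$ comes from $\pi_8(BSO_6)$, so it vanishes by item 2 of Lemma~\ref{lemhomotopy}. The obstruction groups in degrees $9$ and $10$ are zero by item 1. Hence the two maps $X\to T$ are homotopic.
\end{proof}

\begin{remark}
The use of the factor $7$ in (d) is due to Milnor~\cite{milnor}. He applied it to a bundle over a Moore space to show that the tangent bundle and the integral Pontryagin classes of an open manifold are not topological invariants. Theorem~\ref{thmbundles} is a version of his argument for flat bundles of small rank.
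\end{remark}

\section{Results on arithmetic hyperbolic manifolds.}\label{secarith}

This section provides the closed manifolds from which our examples will be assembled. Fix $m\geq2$. Let $\varphi=(1+\sqrt5)/2$, $K=\Q(\sqrt5)$ and $\cO=\Z[\varphi]$, and write $\alpha\mapsto\alpha'$ for the nontrivial automorphism of $K$. The ring $\cO$ is a principal ideal domain whose units are the numbers $\pm\varphi^k$. Consider the quadratic form
\[
q=-\varphi x_0^2+x_1^2+\cdots+x_m^2,
\]
with associated bilinear form $b$ and standard basis $e_0,\ldots,e_m$. The conjugate form $q'$ is positive definite. We take $\Hy^m=\{q=-1,\ x_0>0\}$. For a positive multiple $\ell$ of $24$, let
\[
\Lambda=\{g\in SO(q,\cO)\mid g\equiv I \bmod \ell\}.
\]

We will need the following result.

\begin{theorem}[Deligne and Sullivan~\cite{ds}]\label{thmds}
Let $X$ be a finite complex and let $A$ be a finitely generated subring of $\C$. Suppose that a representation $\pi_1(X)\to GL_k(A)$ is trivial modulo each of two maximal ideals of $A$ with different residue characteristics. Then the associated complex vector bundle over $X$ is trivial.
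\end{theorem}

\begin{lemma}\label{lemlattice}
The group $\Lambda$ preserves $\Hy^m$, and $M=\Hy^m/\Lambda$ is a closed, orientable hyperbolic manifold. Moreover, $TM\otimes\C$ is stably trivial.
\end{lemma}

\begin{proof}
Write $g\in\Lambda$ as a product of reflections in vectors $v_1,\ldots,v_{2k}\in K^{m+1}$. Its spinor norm is $\theta(g)=\prod q(v_i)\in K^*/(K^*)^2$. The reflection in $v$ exchanges the two sheets of $\{q=-1\}$ exactly when $q(v)<0$. It therefore suffices, for the first statement, to show that $\theta(g)$ is trivial.

Since the lattice $\cO^{m+1}$ is unimodular, $\theta(g)$ has even valuation at every odd prime~\cite[92:5]{omeara}. The primes $2$ and $3$ are inert in $K$. Over each of the completions $K_2$ and $K_3$, the congruence $g\equiv I \bmod 24$ shows that $g$ is the square of $\exp(\frac12\log g)\in SO(q)$. So $\theta(g)$ is a square in $K_2$ and in $K_3$. All valuations of $\theta(g)$ are thus even, and it is represented by a unit. Its conjugate is positive because $q'$ is positive definite, so this unit may be taken to be $1$ or $-\varphi$. The norm of $-\varphi$ is $-1$, which is not a square in $\Q_3$. Hence $-\varphi$ is not a square in $K_3$, and $\theta(g)=1$.

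Since $q'$ is definite, $\Lambda$ is a cocompact arithmetic lattice. It is torsion-free, because an element of finite order that is congruent to $I$ modulo both $2$ and $3$ has order a power of both primes. Finally, $TM\oplus\R$ is the flat bundle associated to the inclusion $\Lambda\subset GL_{m+1}(\cO)$, and Theorem~\ref{thmds} applies to its complexification.
\end{proof}

\begin{definition}
For $1\leq i\leq m$, a \emph{wall of color $i$} is a hyperplane $v^\perp\cap\Hy^m$ with $v\in\Lambda e_i$. We denote by $S_i\subset M$ the common image of the walls of color $i$. We define $D>2$ by $\cosh D=\ell^2/2-1$.
\end{definition}

Note that $D\to\infty$ as $\ell\to\infty$.

\begin{lemma}\label{lemwalls}
The walls have the following properties:
\begin{enumerate}
\item Two distinct walls either have different colors and meet orthogonally, or are at distance at least $D$.
\item Each $S_i$ is a closed, embedded, totally geodesic hypersurface, co-oriented by the vectors of $\Lambda e_i$.
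\item $S_1\cap\cdots\cap S_m$ is a single point.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v\in\Lambda e_i$ and $w\in\Lambda e_j$. Then $b(v,w)=\delta_{ij}+\ell\alpha$ for some $\alpha\in\cO$. The conjugates $v',w'$ are unit vectors for the definite form $q'$. Hence $|\delta_{ij}+\ell\alpha'|\leq1$, and so $|\alpha'|\leq2/\ell$.

If $\alpha\neq0$, then $|\alpha\alpha'|\geq1$ gives $|b(v,w)|\geq\ell^2/2-1$, and the two walls are at distance at least $D$. If $\alpha=0$ and $i\neq j$, the walls meet orthogonally. If $\alpha=0$ and $i=j$, then the unit vectors $v',w'$ have inner product $1$, so $v=w$. In particular, each wall determines its color and its vector $v$. This proves items 1 and 2.

For item 3, suppose that $p\in\Hy^m$ is orthogonal to vectors $v_i\in\Lambda e_i$, $1\leq i\leq m$. By item 1 these vectors are orthonormal. They therefore span an orthogonal direct summand of $\cO^{m+1}$, whose complement is generated by one vector $v_0$. After multiplying $v_0$ by a unit, we may assume that the matrix $g$ with columns $v_0,\ldots,v_m$ has determinant $1$. Comparing Gram determinants gives $q(v_0)=-\varphi$, so $g\in SO(q,\cO)$.

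Modulo $\ell$, we have $v_i\equiv e_i$ and $b(v_0,e_i)\equiv b(v_0,v_i)=0$ for $i\geq1$. Thus $v_0$ is congruent to a multiple of $e_0$, and $\det g=1$ forces $v_0\equiv e_0$. Hence $g\in\Lambda$. By Lemma~\ref{lemlattice}, $g$ takes the point $\R e_0\cap\Hy^m$ to $\R v_0\cap\Hy^m=\{p\}$, which proves item 3.
\end{proof}

Define $F_i\colon M\to\R/\Z$ as follows. Where the signed distance $t$ to $S_i$ satisfies $|t|\leq1$, set $F_i=t/2$. Elsewhere, set $F_i=1/2$. Then $F_i$ is continuous and $F_i^{-1}(0)=S_i$. By Lemma~\ref{lemwalls}, the map
\begin{equation}\label{eqF}
F=(F_1,\ldots,F_m)\colon M\to\R^m/\Z^m
\end{equation}
takes the value $0$ at exactly one point, near which it is a local diffeomorphism. So $F$ has degree $\pm1$.

\begin{remark}
Arithmetic manifolds with $m$ orthogonal hypersurfaces meeting in one point, and the resulting degree-one map to a torus, are the basis of the strict hyperbolization of Charney and Davis~\cite{cd}. The congruence and spinor norm arguments go back to Millson~\cite{millson} and to Millson and Raghunathan~\cite{mr}. We have included proofs because we need these properties together with an arbitrarily large separation $D$.
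\end{remark}

\section{Construction of convex cocompact manifolds with prescribed cohomology classes.}\label{secconstr}

\begin{theorem}[Realization Theorem]\label{realize}
Let $U$ be the interior of a compact, connected, parallelizable $m$-manifold with nonempty boundary, where $m\geq2$. Let $\Pi$ be a discrete group and let $a\in H^k(\Pi)$, with $k\geq1$. Suppose that $a$ has nonzero pullback under some map $U\to B\Pi$. Then there is an orientable, convex cocompact hyperbolic $m$-manifold $B$ such that:
\begin{enumerate}
\item $a$ has nonzero pullback under some map $B\to B\Pi$.
\item $TB\otimes\C$ is stably trivial.
\end{enumerate}
\end{theorem}

\begin{proof}
We immerse $U$ in $\R^m$ and form a fiber product with the map~\eqref{eqF}. The result is a compact space that immerses in $M$ and still carries the class $a$. It need not be locally convex. However, its corners are right-angled and far apart, and we will deduce from this that its fundamental group injects in $\Lambda$ with convex cocompact image.

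We begin by choosing constants. The local-to-global theorem for quasigeodesics \cite[Chapter~3]{cdp} gives numbers $R_0,\lambda,c>0$, depending only on $m$, with the following property. If a unit speed path $\gamma$ in $\Hy^m$ satisfies $|s-t|\leq(2m+1)\,d(\gamma(s),\gamma(t))$ whenever $|s-t|<R_0$, then
\begin{equation}\label{eqglobal}
|s-t|\leq\lambda\, d(\gamma(s),\gamma(t))+c\quad\text{for all }s,t.
\end{equation}
Fix $R>\max\{R_0,c\}$. Then fix $\ell$ so large that $D>2(m+1)R$, and let $\Lambda$, $M$ and $F$ be as in Section~\ref{secarith}.

Let $U_0\subset U$ be the relatively compact open set obtained by deleting a collar. Since $U$ is open and parallelizable, there is a local diffeomorphism $\iota\colon U\to\R^m$, by a theorem of Hirsch~\cite{hirsch}. After multiplying $\iota$ by a large constant, we may assume that each $u\in\ol U_0$ has a neighborhood that $\iota$ maps diffeomorphically onto the ball of radius $2\sqrt m$ about $\iota(u)$.

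Give $\R^m$ its usual decomposition into unit cubes and their faces. By a \emph{cube of $U$} we mean the image of a continuous section of $\iota$ over one of these closed cells. Two sections over a connected set that agree at one point agree everywhere. Hence two cubes of $U$ that meet do so in a common face. Let $Y$ be the union of the $m$-dimensional cubes of $U$ that meet $\ol U_0$. By the choice of scale and by compactness, $Y$ is a finite cube complex containing $U_0$.

Let $\wh F\colon\Hy^m\to\R^m/\Z^m$ be the composition of $F$ with the covering projection, and define
\[
\wh Z=\{(y,p)\in Y\times\Hy^m\mid \iota(y)\equiv\wh F(p) \bmod\Z^m\}.
\]
The group $\Lambda$ acts freely and properly on $\wh Z$ through the second coordinate, with compact quotient $Z\subset Y\times M$. Let $\pi\colon\wh Z\to\Hy^m$ and $P\colon Z\to Y$ be the coordinate projections.

\begin{claim}\label{claimclass}
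The class $a$ has nonzero pullback under the composition $Z\to Y\subset U\to B\Pi$.
\end{claim}

\begin{proof}
Let $Z_0=P^{-1}(U_0)$. The projection $Z_0\to M$ is a local homeomorphism, so $Z_0$ is an oriented $m$-manifold. The map $P\colon Z_0\to U_0$ is proper. Over a small ball, which we identify with its image $V\subset\R^m/\Z^m$, it coincides with $F\colon F^{-1}(V)\to V$. Hence it has degree $\pm1$. For $u\in H^k(U_0)$, we thus have
\[
P_*(P^*u\cap[Z_0])=\pm\, u\cap[U_0]
\]
in locally finite homology. By Poincar\'e duality, $P^*\colon H^k(U_0)\to H^k(Z_0)$ is injective. So the pullback of $a$ is nonzero on $Z_0$, and therefore on $Z$.
\end{proof}

Next we describe $\wh Z$ locally. Call an open convex set $\cV\subset\Hy^m$ \emph{adapted} if all the walls that meet it pass through a common point $o\in\cV$. These walls are then mutually orthogonal and have distinct colors. Let $J$ be their set of colors and let $v_j\in\Lambda e_j$, $j\in J$, be their normal vectors. Each $p\in\cV$ has a sign vector
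\[
s(p)=\big(\operatorname{sign}b(p,v_j)\big)_{j\in J}\in\{-1,0,1\}^J.
\]

\begin{claim}\label{claimsheets}
If $\cV$ is adapted, then $\pi^{-1}(\cV)$ is a disjoint union of open subsets of $\wh Z$, which we call \emph{sheets}. Each sheet is mapped homeomorphically by $\pi$ onto a set
\[
\cV_A=\{p\in\cV\mid s(p)\in A\},
\]
where $A\subset\{-1,0,1\}^J$ is nonempty and closed under replacing entries by $0$. In particular, $\cV_A$ is star-shaped about $o$, and every sheet is contractible.
\end{claim}

\begin{proof}
Lift $\wh F$ to a map $\wt F\colon\cV\to\R^m$. Its $i$-th coordinate is an integer exactly on the walls of color $i$. So we may choose the lift so that $\wt F_i\in(0,1)$ for $i\notin J$, while for $j\in J$ the coordinate $\wt F_j(p)$ lies in $(-1,1)$ and has the sign of $b(p,v_j)$.

For a sign vector $s$, let $\tau_s$ be the open cell of $\R^m$ on which $x_i\in(0,1)$ for $i\notin J$, and on which $x_j\in(-1,1)$ has sign $s_j$ for $j\in J$. Then $\wt F(p)\in\tau_{s(p)}$. The cells $\tau_s$ are precisely the cells that have $\tau_0$ as a face.

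Let $z\in\Z^m$, and let $\tau$ be an open cell of $Y$ lying over $\tau_0+z$. Two cells of $Y$ that have $\tau$ as a face and lie over the same cell of $\R^m$ coincide. Hence $\iota$ maps the open star of $\tau$ in $Y$ homeomorphically onto $\bigcup_{s\in A}(\tau_s+z)$, for some set $A$ of sign vectors. This set contains $0$. It is closed under replacing entries by $0$, because $Y$ contains all faces of its cells.

Associate to $(z,\tau)$ the set of pairs $(y,p)\in\pi^{-1}(\cV)$ such that $y$ lies in the open star of $\tau$ and $\iota(y)=\wt F(p)+z$. This set is open, because $\iota(y)-\wt F(p)$ is locally constant on $\pi^{-1}(\cV)$, and $\pi$ maps it homeomorphically onto $\cV_A$. Each $(y,p)\in\pi^{-1}(\cV)$ lies in exactly one such set: it determines $z$, and the cell containing $y$ has exactly one face over $\tau_0+z$.
\end{proof}

Every sufficiently small ball about a point of $\Hy^m$ is adapted, with its center as $o$. So Claim~\ref{claimsheets} shows that $Z$ is locally contractible. Being a compact subset of the manifold $U\times M$, it has the homotopy type of a CW complex. By Claim~\ref{claimclass}, we can choose a component $Z_1$ of $Z$ on which the pullback of $a$ is nonzero.

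Define the length of a path in $Z_1$ to be the length of its projection to $M$. Since the sheets over small balls are star-shaped about their centers, the associated path metric induces the topology of $Z_1$. The universal cover $\wt Z$ of $Z_1$ is therefore a proper geodesic space, on which $\pi_1(Z_1)$ acts freely, properly and cocompactly by isometries. It covers a component of $\wh Z$. Composing this covering with $\pi$ gives a length-preserving map
\[
\dev\colon\wt Z\to\Hy^m,
\]
which is equivariant with respect to a homomorphism $\rho\colon\pi_1(Z_1)\to\Lambda$.

\begin{claim}\label{claimlocal}
If $z_1,z_2\in\wt Z$ and $d(z_1,z_2)<R$, then
\[
d(z_1,z_2)\leq(2m+1)\,d(\dev z_1,\dev z_2).
\]
\end{claim}

\begin{proof}
The nearest point projection to the wall with normal vector $v$ is the $1$-Lipschitz map
\[
p\longmapsto\frac{p-b(p,v)v}{\sqrt{1+b(p,v)^2}}.
\]
If $w$ is orthogonal to $v$, this map multiplies $b(p,w)$ by a number in $(0,1]$. So it preserves $w^\perp$ and each of its two sides, and it does not increase the distance to $w^\perp$. Consequently, projecting a point successively to several mutually orthogonal walls takes it to their intersection, and moves it by at most the sum of its distances to those walls.

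Put $p_i=\dev z_i$. Let $\cW$ be the set of walls that meet the open ball $B(p_1,R)$. By Lemma~\ref{lemwalls}, they are mutually orthogonal and there are at most $m$ of them. Project $p_1$ successively to all of them, and call the resulting point $o$. Then $d(p_1,o)\leq mR$, so the open ball $B(o,(m+1)R)$ contains $B(p_1,R)$. Since $D>2(m+1)R$, the walls that meet this larger ball are also mutually orthogonal.

Delete from $B(o,(m+1)R)$ the walls that do not belong to $\cW$, and let $\cV$ be the component that contains $p_1$. This is an open convex set containing $B(p_1,R)$. The projection to a wall of $\cW$ fixes $o$ and preserves the sides of the deleted walls, so it maps $\cV$ into itself. In particular $o\in\cV$, and $\cV$ is adapted.

A geodesic of $\wt Z$ from $z_1$ to $z_2$ is mapped by $\dev$ into $B(p_1,R)$. Its image in $\wh Z$ therefore lies in a single sheet over $\cV$, which we identify with $\cV_A$. Since this sheet is contractible, every path in $\cV_A$ from $p_1$ to $p_2$ lifts to a path of the same length from $z_1$ to $z_2$.

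It remains to find a short path in $\cV_A$. Let $\delta=d(p_1,p_2)$, and let $I$ be the set of indices at which $s(p_1)$ and $s(p_2)$ differ. Each wall of $\cW$ with color in $I$ meets the segment $[p_1,p_2]$, so it lies within distance $\delta$ of $p_1$. Project $p_1$ successively to these walls, obtaining a point $p_3\in\cV$ with $d(p_1,p_3)\leq m\delta$. The vector $s(p_3)$ is zero on $I$, and off $I$ it agrees with both $s(p_1)$ and $s(p_2)$. So $s(p_3)\in A$.

An interior point of a geodesic segment is a positive linear combination of its endpoints. Hence the interior points of $[p_1,p_3]$ have sign vector $s(p_1)$, and those of $[p_3,p_2]$ have sign vector $s(p_2)$. The union of these two segments thus lies in $\cV_A$, and its length is at most $m\delta+(m+1)\delta$.
\end{proof}

By Claim~\ref{claimlocal}, inequality~\eqref{eqglobal} applies to the image under $\dev$ of any geodesic of $\wt Z$. Hence, for all $z_1,z_2\in\wt Z$,
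\begin{equation}\label{eqqi}
d(\dev z_1,\dev z_2)\leq d(z_1,z_2)\leq\lambda\, d(\dev z_1,\dev z_2)+c.
\end{equation}
If $\dev z_1=\dev z_2$, then $d(z_1,z_2)\leq c<R$, and Claim~\ref{claimlocal} gives $z_1=z_2$. So $\dev$ is injective, and therefore so is $\rho$. Let $\Gamma\subset\Lambda$ be the image of $\rho$. By~\eqref{eqqi} and the \v{S}varc--Milnor lemma, the orbit maps $\Gamma\to\Hy^m$ are quasi-isometric embeddings. Equivalently, $B=\Hy^m/\Gamma$ is convex cocompact.

The manifold $B$ covers $M$, so Lemma~\ref{lemlattice} shows that it is orientable and satisfies item 2. The map $\dev$ descends to a map $Z_1\to B$ that is an isomorphism on fundamental groups. The map $Z_1\to B\Pi$ therefore factors through $B$ up to homotopy. Since the pullback of $a$ is nonzero on $Z_1$, it is nonzero on $B$. This proves item 1 and finishes the proof of Theorem~\ref{realize}.
\end{proof}

\begin{remark}
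The space $Z$ is a version of the Charney--Davis hyperbolization~\cite{cd} of the cube complex $Y$. That this procedure gives constant curvature where the cubulation is flat is a known observation. The use of widely separated singularities to prove that a developing map is a quasi-isometric embedding is an idea of Gromov and Thurston~\cite{gt}. For a different construction of hyperbolic manifolds with nonzero torsion characteristic classes, at the prime $2$, see Chen~\cite{chen}.
\end{remark}

\section{The proof of Theorem~\ref{main}.}

We first apply Theorem~\ref{realize} to the class $x^4\in H^8(\Z/7)$ that appears in~\eqref{eqpont}.

\begin{lemma}\label{lembase}
There is an orientable, convex cocompact hyperbolic $9$-manifold $B=\Hy^9/\Gamma$, with $TB\otimes\C$ stably trivial, and a homomorphism $\psi\colon\Gamma\to\Z/7$ such that $\psi^*x^4\neq0$.
\end{lemma}

\begin{proof}
By fact (e) of Section~\ref{secbundles}, the reduced homology of $B\Z/7$ with coefficients in $\pi_j^s$ vanishes for $1\leq j\leq10$. The Atiyah--Hirzebruch spectral sequence then shows that the Hurewicz map $\pi_9^s(B\Z/7)\to H_9(B\Z/7)\cong\Z/7$ is onto. By the Pontryagin--Thom construction, there is a closed, stably parallelizable $9$-manifold $Q$ and a map $Q\to B\Z/7$ that takes $[Q]$ to a nonzero class. Passing to a component, we may assume that $Q$ is connected.

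The group $H^9(\Z/7;\Z/7)$ is generated by the product of a class of degree one with the reduction of $x^4$. Hence $x^4$ has nonzero pullback to $Q$. Let $U$ be the complement of a closed ball in $Q$. The restriction $H^8(Q)\to H^8(U)$ is injective. Also, $U$ is parallelizable, since it has the homotopy type of an $8$-complex and its tangent bundle is stably trivial of rank $9$. Now apply Theorem~\ref{realize} with $\Pi=\Z/7$ and $a=x^4$.
\end{proof}

Fix $n\geq15$, and let $B$, $\Gamma$ and $\psi$ be as in Lemma~\ref{lembase}. After a real change of basis, we regard $\Gamma$ as a subgroup of $SO(9,1)$. Extend $\sigma_0$ and $\sigma_1$ to representations in $SO(n-9)$ by adding trivial summands. For $i=0,1$, let $\Gamma$ act on $\R^{9,1}\oplus\R^{n-9}$ by
\[
\gamma\cdot(p,v)=\big(\gamma p,\ \sigma_i(\psi(\gamma))v\big),
\]
and denote the resulting subgroup of $SO(n,1)$ by $\Gamma_i$. This group preserves a totally geodesic $\Hy^9\subset\Hy^n$ and acts on it as $\Gamma$ does. Hence
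\[
N_i=\Hy^n/\Gamma_i
\]
is an orientable, convex cocompact hyperbolic $n$-manifold. The two actions agree on $\ker\psi$, which has index $7$. This proves item~\ref{itcover} of Theorem~\ref{main}.

Let $\eta_i=\psi^*\xi_i\oplus\R^{n-15}$ be the flat bundle over $\ol B$ with holonomy $\sigma_i\circ\psi$.

\begin{lemma}\label{lemdisk}
There is a smooth function $f\colon\ol B\to[0,\infty)$, positive on $B$ and vanishing to first order on $\partial\ol B$, such that $\ol N_i$ is diffeomorphic to the subset $\{|w|^2\leq f\}$ of the total space of $\eta_i$. In particular, $\ol N_i$ is the disk bundle of $\eta_i$ with its corners rounded.
\end{lemma}

\begin{proof}
We use the projective ball model, and write $L\subset\mathbb S^8$ for the limit set of $\Gamma$. The manifold $\ol N_i$ is the quotient by $\Gamma_i$ of
\[
\{(u,v)\in\R^9\times\R^{n-9}\mid |u|^2+|v|^2\leq1,\ u\notin L\}.
\]
An element $\gamma\in\Gamma$ takes the vector $(1,u)\in\R^{9,1}$ to $j(\gamma,u)(1,\gamma u)$, where $j(\gamma,u)>0$. It therefore acts by
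\[
(u,v)\longmapsto\big(\gamma u,\ j(\gamma,u)^{-1}\sigma_i(\psi(\gamma))v\big).
\]
Using a partition of unity on $\ol B$, choose a smooth positive function $h$ on $\{|u|\leq1\}\setminus L$ such that $h(\gamma u)=h(u)/j(\gamma,u)$. Then $w=v/h(u)$ transforms by $\sigma_i\circ\psi$. Since $1-|\gamma u|^2=(1-|u|^2)/j(\gamma,u)^2$, the function $f=(1-|u|^2)/h(u)^2$ descends to $\ol B$. The inequality $|u|^2+|v|^2\leq1$ now reads $|w|^2\leq f$.

Passing from the projective model to the conformal model replaces a collar coordinate $t$ along the boundary by $\sqrt t$. This does not change the diffeomorphism type of $\ol N_i$.
\end{proof}

\begin{lemma}\label{lemlip}
Let $N$ and $N'$ be noncompact, convex cocompact hyperbolic manifolds. Then every PL homeomorphism $\ol N\to\ol{N'}$ restricts to a bi-Lipschitz homeomorphism $N\to N'$.
\end{lemma}

\begin{proof}
In the conformal model, the hyperbolic metric of $N$ has the form $t^{-2}g$. Here $g$ is a smooth metric on the compact manifold $\ol N$, and $t$ is a function comparable to the $g$-distance to $\partial\ol N$. Write the metric of $N'$ as $(t')^{-2}g'$ in the same way. A PL homeomorphism is a smooth embedding on each simplex of a finite triangulation, so it is bi-Lipschitz from $g$ to $g'$. It therefore changes the distance to the boundary by a bounded factor. Hence it changes hyperbolic lengths by a bounded factor.
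\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{thmbundles} with $W=\ol B$, the disk bundles of $\psi^*\xi_0$ and $\psi^*\xi_1$ are PL homeomorphic. So are their products with an $(n-15)$-dimensional disk. Lemmas~\ref{lemdisk} and~\ref{lemlip} now give item~\ref{itpl}.

The bundle projection $\ol N_i\to\ol B$ is a homotopy equivalence, under which $T\ol N_i$ corresponds to $T\ol B\oplus\eta_i$. Since $TB\otimes\C$ is stably trivial, we have $p_2(N_i)=c_4(\eta_i\otimes\C)=\psi^*p_2(\xi_i)$. By~\eqref{eqpont} and Lemma~\ref{lembase},
\[
p_2(N_0)=0,\qquad p_2(N_1)=\psi^*x^4\neq0.
\]
As $7x^4=0$, this proves item~\ref{itpont}.

The class $p_2(\partial\ol N_i)$ is the restriction of $p_2(\ol N_i)$. Let $\nu$ be a unit section of a trivial summand of $\eta_i$. Then $\sqrt f\,\nu$ is a continuous section of the projection $\partial\ol N_i\to\ol B$. So this projection is injective on cohomology, and item~\ref{itbdry} follows. Item~\ref{itcover} was proved above.

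It remains to prove the last statement. Given two noncompact, convex cocompact hyperbolic $n$-manifolds, we can remove a small embedded half-space from each and glue along the bounding hyperplanes. The result is again a convex cocompact hyperbolic manifold, and its compactification is the boundary connected sum of the two given ones. By Lemma~\ref{lemdisk}, the boundaries $\partial\ol N_i$ are connected. Orient $N_0$ and $N_1$ so that the homeomorphism of item~\ref{itpl} preserves orientation. For $1\leq k\leq r$, let $N(k)$ be the oriented sum of $k$ copies of $N_1$ and $r-k$ copies of $N_0$. The compactifications of these manifolds are all PL homeomorphic, so Lemma~\ref{lemlip} shows that the $N(k)$ are pairwise bi-Lipschitz homeomorphic.

To distinguish them, let $N$ be any convex cocompact hyperbolic manifold. By the theorems of Grushko and Kurosh, $\pi_1(N)$ is the free product of a free group and finitely many noncyclic, freely indecomposable subgroups, and the latter are unique up to order and conjugacy. Let $\mu(N)$ be the number of these subgroups on which $p_2(N)\in H^8(\pi_1(N))$ has nonzero restriction. Then $\mu$ is a diffeomorphism invariant, and it is additive under boundary connected sums. We have $\mu(N_0)=0$. Since $H^8$ of a free product is the direct sum of the groups $H^8$ of its factors, we also have $\mu(N_1)>0$. So the numbers $\mu(N(k))=k\,\mu(N_1)$ are distinct, and no two of the manifolds $N(k)$ are diffeomorphic.
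\end{proof}

\begin{proof}[Proof of Corollary~\ref{corext}]
The bi-Lipschitz homeomorphism $N_0\to N_1$ lifts to a bi-Lipschitz homeomorphism of $\Hy^n$ that conjugates $\Gamma_0$ to $\Gamma_1$. Its boundary map $f$ is quasiconformal and conjugates the same groups. A diffeomorphism of $\Hy^n$ conjugating $\Gamma_0$ to $\Gamma_1$ would descend to a diffeomorphism $N_0\to N_1$, contradicting Theorem~\ref{main}. Finally, suppose that an assignment $E$ as in the statement existed. Then each relation $f\gamma_0=\gamma_1f$, with $\gamma_i\in\Gamma_i$, would give $E(f)\gamma_0=\gamma_1E(f)$, so $E(f)$ would be such a diffeomorphism.
\end{proof}

\end{document}
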